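\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=2.5cm]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CC}{\mathcal C}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{\lvert\!\lvert\!\lvert #1\rvert\!\rvert\!\rvert}
\DeclareMathOperator{\Div}{div}

\begin{document}

\title{The Kraichnan--Batchelor spectrum for a deterministically driven two-dimensional fluid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the two-dimensional Euler and Navier--Stokes equations in a uniformly strained periodic box, with a small, analytic, time-periodic force. All Euler solutions with small analytic data converge to a single time-periodic weak solution. For nondegenerate forces this solution has infinite enstrophy, carries a positive enstrophy flux $\eta$, and obeys the $k^{-3}$ law: the squared $L^2$ norm of its vorticity below wavenumber $N$ equals $(2\eta/\Lambda)\log N$ up to a bounded error, where $\Lambda$ is the Lyapunov exponent of the flow. For Navier--Stokes, with the force held fixed, the same law holds nearly up to the dissipation wavenumber $\nu^{-1/2}$, and the long-time enstrophy dissipation rate tends to $\eta$ as $\nu\to0$.
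\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
{\small\tableofcontents}

\section{Introduction}

The vorticity of a forced incompressible fluid in two dimensions solves
\begin{equation}\label{eq:intro}
\partial_t\omega+u\cdot\nabla\omega=\nu\Delta\omega+f,\qquad \operatorname{curl}u=\omega,\qquad \Div u=0 .
\end{equation}
Kraichnan \cite{K67}, Leith \cite{Leith} and Batchelor \cite{B69} predicted that enstrophy injected at large scales travels to small scales at a constant rate, that it is dissipated there however small $\nu$ is, and that the energy spectrum along the way is proportional to $k^{-3}$. In terms of the vorticity, the last prediction reads
\begin{equation}\label{eq:KB}
\sum_{N<|\xi|\le MN}|\hat\omega(t,\xi)|^2\approx\log M,\qquad 1\ll N<MN\ll\nu^{-1/2}.
\end{equation}
This is the law that Batchelor had derived earlier for a passive scalar \cite{B59}. The difference is that vorticity generates the velocity that carries it.

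Liss and Mattingly \cite{LM} recently proved a cumulative Batchelor law for a passive scalar with a deterministic source. Their scalar starts smooth and converges to a periodic state just outside $L^2$, rough enough to carry a flux to infinite wavenumber. They relate this to Onsager's picture of ideal turbulence, and they observe that few forced systems have been shown to reach such a state from smooth data. The further examples that they list are shell models and the stochastic Burgers equation.

We prove that the nonlinear equation \eqref{eq:intro} behaves in this way. The setting is a periodic box deformed by a uniform strain, as in Batchelor's original argument. For $\nu=0$, all small analytic data converge to one rough periodic solution, which satisfies \eqref{eq:KB} at every scale, with an exact constant. For $\nu>0$ we obtain \eqref{eq:KB} over almost the whole predicted range, together with anomalous dissipation of enstrophy. The force depends neither on $\nu$ nor on the range of scales. We know of no earlier proof of \eqref{eq:KB} for the long-time behavior of the Euler or Navier--Stokes equations with a fixed deterministic force.

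Although the force is small, the nonlinearity does not stay small. By \eqref{eq:KB}, the velocity gradient induced by the modes below $N$ has root mean square of order $\sqrt{\log N}$, so it eventually dominates the imposed strain. The limiting velocity is not Lipschitz, and its vorticity is not even in $L^2$. Controlling this feedback for all time is the main task of the paper.

\subsection{Background and previous works}

For passive scalars in random flows with white-in-time sources, the cumulative Batchelor law was proved by Bedrossian, Blumenthal and Punshon-Smith \cite{BBPS}. Finer properties of the spectrum are studied in \cite{CR,BC}. The deterministic result of \cite{LM} concerns a prescribed Lipschitz flow with zero diffusivity, and determines the cumulative spectrum up to constant factors. In all of these works the equation for the scalar is linear.

For \eqref{eq:intro}, rigorous results on the cascade have mostly been conditional or negative. Flux laws for the stochastic equations are derived in \cite{BCPW} under hypotheses on the dissipation. Enstrophy defects of weak solutions are analyzed in \cite{Eyink,LMN}. Constantin and Ramos \cite{CRa} showed that a fixed linear friction rules out anomalous dissipation of enstrophy. There is no friction in our setting.

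On the physical side, the growth of the self-induced gradient led Kraichnan \cite{K71} to correct the spectrum by a factor $(\log k)^{-1/3}$. It is also well known that strain suppresses the Kelvin--Helmholtz instability of vortex sheets and filaments \cite{Moore,DHJS,KF}. Our proof turns this mechanism into a nonlinear estimate. It borrows regularity along a transported vector field from the vortex patch problem \cite{Chemin,Danchin}, analytic norms from the theory of vortex sheets \cite{SSBF,DR}, and an anisotropic splitting from the theory of transfer operators \cite{BKL,BT}. Anosov maps coupled to their own density through a smoothing interaction are treated in \cite{BLS}. The Biot--Savart law gains only one derivative, which is too little for a coupling of that type.

\section{Results and discussion}\label{sec:results}

Write $z=(x,y)$ and $A=\operatorname{diag}(1,-1)$. Fix a lattice $\Gamma\subset\R^2$ of covolume one and a time $\tau>0$ such that $e^{\tau A}\Gamma=\Gamma$. For example, rotate $\Z^2$ so that the eigenvectors of $\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$ lie on the axes. The torus $M_t=\R^2/e^{tA}\Gamma$ moves with the strain and returns to itself at time $\tau$. These are the Kraynik--Reinelt boundary conditions \cite{KR}. Functions at time $t$ are defined on $M_t$, and $\av g$ denotes the integral of $g$ over $M_t$. We study
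\begin{equation}\label{eq:NS}
\partial_t\omega+(Az+v)\cdot\nabla\omega=\nu\Delta\omega+\eps F,\qquad v=\nabla^\perp\Delta^{-1}\omega,\qquad \omega(0)=\omega_{\rm in},
\end{equation}
with $\nabla^\perp=(-\partial_y,\partial_x)$ and $0\le\nu\le1$. The field $Az$ is an irrotational steady solution of the unforced equations. Thus \eqref{eq:NS} is exactly \eqref{eq:intro} for $u=Az+v$, and the strain supplies no enstrophy.

Fix $R\in(0,1]$. We assume throughout that $F$ is smooth and $\tau$-periodic in time, that $F(t)$ and $\omega_{\rm in}$ have mean zero, and that
\begin{equation}\label{eq:data}
\sum_{\alpha}\frac{R^{|\alpha|}}{\alpha!}\sup_t\|\partial_z^\alpha F(t)\|_{C^2}\le1,\qquad
\sum_{\alpha}\frac{R^{|\alpha|}}{\alpha!}\|\partial_z^\alpha\omega_{\rm in}\|_{C^2}\le\eps .
\end{equation}
Let $\Gamma^*$ be the lattice of frequencies on $M_0$, and expand $F(t,z)=\sum_{\xi\in\Gamma^*}f_\xi(t)\exp(i\,e^{-tA}\xi\cdot z)$. Define
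\begin{equation}\label{eq:eta0}
\eta_0=\frac1{2\tau}\sum_{\xi}\Big|\int_\R f_\xi(t)\,dt\Big|^2 ,
\end{equation}
where the sum contains one $\xi$ from each orbit of $e^{\tau A}$ on $\Gamma^*\setminus\{0\}$. The integrals converge, because no nonzero element of $\Gamma^*$ lies on an axis. We call $F$ \emph{nondegenerate} if $\eta_0>0$. This fails only if all the integrals vanish. An example is
\[
F(t,z)=\sum_{n\in\Z}\psi(t-n\tau)\cos\big(e^{-(t-n\tau)A}\xi\cdot z\big),
\]
where $\xi\in\Gamma^*\setminus\{0\}$ and $\psi\in C_c^\infty(\R)$ is small and has nonzero integral.

We write $\CC^s=B^s_{\infty,\infty}$ for the H\"older--Zygmund spaces, and $\Pi_{\le N}$ for the projection onto frequencies $|\xi|\le N$. The constants $C,c>0$ depend only on $\Gamma$, $\tau$, $R$ and the exponents under discussion. In particular, they do not depend on $\eps$, $\nu$, $t$ or $N$.

\subsection{The Euler equations}

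\begin{theorem}\label{thm:euler}
For all sufficiently small $\eps$, equation \eqref{eq:NS} with $\nu=0$ has a $\tau$-periodic weak solution $\omega_\infty$, bounded in $\CC^{-s}$ for every $s>0$, with the following properties. Let $\omega$ be any solution with $\nu=0$ and data satisfying \eqref{eq:data}, and let $\Phi_t$ be its flow map.
\begin{enumerate}
\item For every $s>0$ we have $\|\omega(t)-\omega_\infty(t)\|_{\CC^{-s}}\le C_s\eps e^{-c_st}$.
\item The injection rate $\eta=\tau^{-1}\int_0^\tau\av{\eps F\omega_\infty}\,dt$ satisfies $|\eta-\eps^2\eta_0|\le C\eps^{2+1/7}$. Moreover, $\big|\|\omega(t)\|_{L^2}^2-2\eta t\big|\le C\eps^2$ for all $t\ge0$.
\item The Lyapunov exponent $\Lambda=\lim_{t\to\infty}t^{-1}\av{\log|\partial_x\Phi_t|}$ exists, does not depend on $\omega_{\rm in}$, and satisfies $|\Lambda-1|\le C\eps^2$. For all $t\in\R$ and $N\ge2$,
\begin{equation}\label{eq:law}
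\Big|\,\|\Pi_{\le N}\omega_\infty(t)\|_{L^2}^2-\frac{2\eta}{\Lambda}\log N\Big|\le C\eps^2 .
\end{equation}
\end{enumerate}
\end{theorem}

The error in \eqref{eq:law} is bounded uniformly in $N$, so we may subtract the estimates at two wavenumbers. The result is the energy spectrum $(\eta/\Lambda)k^{-3}$ on shells of fixed ratio. To state it together with the flux law, let $P_N=\chi(|\nabla|/N)$, where $\chi\in C_c^\infty$ equals one near zero. Let $v_\infty$ be the velocity of $\omega_\infty$. The mean enstrophy flux through wavenumber $N$ is
\[
\mathcal T_N=\frac1\tau\int_0^\tau\big\langle P_N\omega_\infty\,\big([P_N,Az\cdot\nabla]\omega_\infty+P_N\Div(v_\infty\omega_\infty)\big)\big\rangle\,dt .
\]

\begin{corollary}\label{cor:shell}
Let $F$ be nondegenerate. There is $M>1$ such that, for all sufficiently small $\eps$, all $t$ and all $N\ge2$,
\[
\eta\log M\le\sum_{N<|\xi|\le MN}|\hat\omega_\infty(t,\xi)|^2\le3\eta\log M,\qquad\text{and}\qquad\lim_{N\to\infty}\mathcal T_N=\eta>0 .
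\]
In particular, $\omega_\infty(t)\notin L^2$ for every $t$.
\end{corollary}

\begin{remark}[No logarithmic correction]
Kraichnan's correction would give growth like $(\log N)^{2/3}$ in \eqref{eq:law} once the self-induced gradient exceeds the imposed strain. Here it does so when $\log N\gg\eta^{-1}$, yet \eqref{eq:law} continues to hold. The reason is that the unbounded part of $\nabla v$ is a shear along the vorticity filaments, which does not stretch them. This does not contradict the prediction for isotropic turbulence. It does show that an unbounded self-induced gradient is not enough to produce the correction.
\end{remark}

\subsection{The Navier--Stokes equations}

\begin{theorem}\label{thm:NS}
Fix $\gamma\in(0,1/4]$, and let $\eps$ be sufficiently small depending on $\gamma$. For every $\nu\in(0,1]$, each solution of \eqref{eq:NS}--\eqref{eq:data} has the following properties, with $v_\infty$, $\eta$ and $\Lambda$ as above.
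\begin{enumerate}
\item For all $t\ge0$ we have $\|v(t)-v_\infty(t)\|_{L^\infty}\le C\eps(e^{-t/7}+\nu^{1/10})$.
\item The enstrophy dissipation satisfies
\[
\limsup_{T\to\infty}\Big|\frac1T\int_0^T\nu\|\nabla\omega(t)\|_{L^2}^2\,dt-\eta\Big|\le C\eps^2\nu^{1/10}.
\]
\item For $2\le N\le\nu^{-1/2+\gamma}$ and $t\ge C\log N$,
\begin{equation}\label{eq:lawnu}
\Big|\,\|\Pi_{\le N}\omega(t)\|_{L^2}^2-\frac{2\eta}{\Lambda}\log N\Big|\le C\eps^2 .
\end{equation}
For $N\ge\nu^{-1/2-\gamma}$ and $t\ge0$ we have $\|(1-\Pi_{\le N})\omega(t)\|_{L^2}\le C\eps\nu^\gamma$.
\end{enumerate}
\end{theorem}

For nondegenerate $F$, part (2) is anomalous dissipation of enstrophy, with the long-time limit taken before the inviscid limit. Part (3) locates the end of the inertial range at $\nu^{-1/2}$, up to an arbitrarily small power of $\nu$.

\begin{remark}[Scope]
Rescaling time turns \eqref{eq:NS} into the problem with strain rate $\eps^{-1/2}$ and a force of order one. Small forcing is therefore the same as strong strain, which corresponds to the large-amplitude regime of \cite{LM}. The imposed strain and the analyticity of the data are both essential to our proof. We do not treat the fixed torus without strain.
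\end{remark}

\section{Proof of main theorems}\label{sec:main}

We state three estimates and deduce the theorems from them. The estimates are proved in Sections~\ref{sec:apriori}, \ref{sec:stab} and~\ref{sec:spec}, respectively.

We write $\|\cdot\|_s$ for the norm of $\CC^s$, and $a\lesssim b$ for $a\le Cb$. We use the following standard facts \cite[Chapter 2]{BCD}. If $\beta\in(1/2,1)$, then
\begin{equation}\label{eq:product}
\|fg\|_s\lesssim\|f\|_\beta\|g\|_s\qquad\text{for }s\in\{\beta-1,\beta\}.
\end{equation}
The norms $\|\cdot\|_s$ are log-convex in $s$. A smooth Fourier multiplier homogeneous of degree $d$ maps mean-zero elements of $\CC^s$ to $\CC^{s-d}$. For $s>0$,
\begin{equation}\label{eq:proj}
\|\Pi_{\le N}g\|_{L^2}\lesssim N^s\|g\|_{-s},\qquad\|(1-\Pi_{\le N})g\|_{L^2}\lesssim N^{-s}\|g\|_s .
\end{equation}
All constants are uniform in $t$, since $M_t$ is periodic in $t$.

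We also use the classical two-dimensional theory \cite[Chapter 3]{MB}: solutions of \eqref{eq:NS} are global and smooth, and on bounded time intervals they converge in $C^\infty$ to the Euler solution as $\nu\to0$. The usual proof applies in the variable $e^{-tA}z$, where the domain is fixed and the maximum principle bounds $\omega$.

\subsection{Key estimates}

Let $D_t=\partial_t+(Az+v)\cdot\nabla$. The flow carries the horizontal lines at the initial time to curves that we call \emph{leaves}. Their slope $m$ and stretching rate $a$ are defined by
\begin{equation}\label{eq:riccati}
X=\partial_x+m\partial_y,\qquad D_tm=-2m+Xv_2-mXv_1,\qquad m(0)=0,\qquad a=1+Xv_1 .
\end{equation}
This is an ordinary differential equation along trajectories, so $m$ exists and is smooth as long as it is bounded. A direct computation gives $[D_t,X]=-aX$. Hence the flow maps leaves to leaves and multiplies $X$ by $\exp\int a\,dt$. We also introduce the nondiffusive scalar $\theta$ given by
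\begin{equation}\label{eq:theta}
D_t\theta=F,\qquad\theta(0)=0 .
\end{equation}

\begin{proposition}[Uniform bounds]\label{prop:bounds}
Let $\beta\in[9/10,1)$ and $\kappa=\beta/2-1/3$, and let $\eps$ be small depending on $\beta$. For all $\nu\in[0,1]$ the slope $m$ is global, and for all $t\ge0$,
\begin{gather}
\|v\|_\beta+\|m\|_\beta+\|\partial_ym\|_\beta+\|\omega\|_{\beta-1}+\nu\|\omega\|_{\beta+1}\lesssim\eps,\label{eq:bounds}\\
\|\omega-\eps\theta\|_{-1/3}\lesssim\eps(e^{-t/6}+\nu^\kappa).\label{eq:omth}
\end{gather}
\end{proposition}

\begin{proposition}[Stability]\label{prop:stab}
Let $\eps$ be small and let $t_0'\le t_0$ belong to $\tau\Z$. Let $\omega$ be a solution with viscosity $\nu\in[0,1]$ started at time $t_0$, and let $\omega'$ be an Euler solution started at time $t_0'$, both with data satisfying \eqref{eq:data}. Then for $t\ge t_0$,
\[
\|v-v'\|_{L^\infty}+\|m-m'\|_{L^\infty}\lesssim\eps\big(e^{-(t-t_0)/7}+\nu^{1/10}\big).
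\]
\end{proposition}

\begin{proposition}[Spectrum]\label{prop:spec}
Let $\eps$ be small and $\nu\in[0,1]$. Set $\varphi(t)=\av{F(t)\theta(t)}$.
\begin{enumerate}
\item[(a)] For every $s>0$ we have $\sup_t\|\theta(t)\|_{-s}\le C_s$.
\item[(b)] For all $t\ge0$ we have $\big|\tau^{-1}\int_t^{t+\tau}\varphi\,dt'-\eta_0\big|\lesssim\eps^{1/7}+e^{-t/6}$.
\item[(c)] Let $\varphi_*$ and $a_*\ge1/2$ be $\tau$-periodic functions bounded by $C_*$, with means $\bar\varphi$ and $\bar a$. Suppose that $N\ge2$, $t\ge2\log(2N)$, and
\[
|\varphi-\varphi_*|+|\av a-a_*|\le C_*/\log N\qquad\text{on }[t-2\log(2N),t].
\]
Then $\|\Pi_{\le N}\theta(t)\|_{L^2}^2=(2\bar\varphi/\bar a)\log N+O(1)$, with an error that may also depend on $C_*$.
\end{enumerate}
\end{proposition}

\subsection{Proofs of Theorems~\ref{thm:euler} and~\ref{thm:NS}}

\textbf{Step 1} (The limit). If $\omega$ is an Euler solution, then $\omega(\cdot+n\tau)$ is an Euler solution started at time $-n\tau$. By Proposition~\ref{prop:stab}, $(v,m)(t+n\tau)$ converges uniformly on $M_t$ as $n\to\infty$. The limit $(v_\infty,m_\infty)$ is $\tau$-periodic. Comparing an arbitrary solution with these translates gives, for all $\nu\in[0,1]$,
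\begin{equation}\label{eq:conv}
\|v-v_\infty\|_{L^\infty}+\|m-m_\infty\|_{L^\infty}\lesssim\eps(e^{-t/7}+\nu^{1/10}).
\end{equation}
This proves Theorem~\ref{thm:NS}(1). Put $\omega_\infty=\operatorname{curl}v_\infty$.

When $\nu=0$, the difference $\omega-\eps\theta$ is transported, so it is bounded by $\eps$. Proposition~\ref{prop:spec}(a) then gives $\|\omega\|_{-s}\le C_s\eps$ for every $s>0$. Interpolating with \eqref{eq:conv} proves Theorem~\ref{thm:euler}(1). By \eqref{eq:product}, the product $v\omega$ passes to the limit in $\CC^{-1/3}$, so $\omega_\infty$ is a weak solution.

\smallskip
\textbf{Step 2} (Injection and dissipation). Set $\varphi_*=\eps^{-1}\av{F\omega_\infty}$, so that $\eta=\eps^2\bar\varphi$. Integration by parts, \eqref{eq:conv} and \eqref{eq:omth} give
\begin{equation}\label{eq:inj}
|\eps^{-1}\av{F\omega}-\varphi_*|+|\varphi-\varphi_*|\lesssim e^{-t/7}+\nu^{1/10}.
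\end{equation}
Together with Proposition~\ref{prop:spec}(b), this gives the estimate on $\eta-\eps^2\eta_0$. Now integrate the balance
\[
\frac12\frac{d}{dt}\|\omega\|_{L^2}^2+\nu\|\nabla\omega\|_{L^2}^2=\eps\av{F\omega}
\]
and use \eqref{eq:inj}. For $\nu=0$ this completes Theorem~\ref{thm:euler}(2). For fixed $\nu>0$, the norm $\|\omega\|_{L^2}$ is bounded by \eqref{eq:bounds}, and we obtain Theorem~\ref{thm:NS}(2).

\smallskip
\textbf{Step 3} (The Lyapunov exponent). We have $\av a=1+\av{m\,\partial_yv_1}=1+O(\eps^2)$. Define $a_*$ by the same formula with $(v_\infty,m_\infty)$, and let $\Lambda$ be its mean. Interpolating between \eqref{eq:conv} and \eqref{eq:bounds} gives convergence in $\CC^{2/3}$, and hence
\begin{equation}\label{eq:aconv}
|\av a-a_*|\lesssim e^{-ct}+\nu^c .
\end{equation}
Along trajectories, $\partial_x\Phi_t=\exp(\int_0^ta)\,X$. Since $m$ is bounded and $\Phi_t$ preserves area, $\Lambda$ is the limit in Theorem~\ref{thm:euler}(3).

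\smallskip
\textbf{Step 4} (The spectrum). Let $\beta=1-\gamma/3$, so that $\kappa=(1-\gamma)/6$. Suppose $2\le N\le\nu^{-1/2+\gamma}$, with no upper bound on $N$ if $\nu=0$. Let $t\ge C\log N$ with $C$ large. By \eqref{eq:inj} and \eqref{eq:aconv}, Proposition~\ref{prop:spec}(c) applies and gives
\[
\|\Pi_{\le N}\eps\theta(t)\|_{L^2}^2=(2\eta/\Lambda)\log N+O(\eps^2).
\]
By \eqref{eq:omth} and \eqref{eq:proj},
\[
\|\Pi_{\le N}(\omega-\eps\theta)(t)\|_{L^2}\lesssim\eps N^{1/3}(e^{-t/6}+\nu^\kappa)\lesssim\eps N^{-\gamma/3}.
\]
These two estimates imply \eqref{eq:lawnu}. Taking $\nu=0$ and $\gamma=1/4$, and passing to the limit along the times $t+n\tau$, gives \eqref{eq:law}. Finally, for $N\ge\nu^{-1/2-\gamma}$, the bounds \eqref{eq:bounds} and \eqref{eq:proj} give $\|(1-\Pi_{\le N})\omega\|_{L^2}\lesssim\eps\nu^{-1}N^{-2+\gamma/3}\le\eps\nu^\gamma$. \qed

\begin{proof}[Proof of Corollary~\ref{cor:shell}]
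For small $\eps$ we have $\eta\ge\eps^2\eta_0/2$ and $|\Lambda-1|\le1/10$. The shell estimate follows from \eqref{eq:law} once $\eta_0\log M$ is large. Integrating the equation for $\|P_N\omega_\infty\|_{L^2}^2$ over one period gives $\mathcal T_N=\tau^{-1}\int_0^\tau\eps\av{\omega_\infty P_N^2F}\,dt$, which tends to $\eta$.
\end{proof}

\section{Analyticity along the leaves}\label{sec:apriori}

This section proves Proposition~\ref{prop:bounds}. Although $v$ is not uniformly Lipschitz, its component across the leaves is. We keep that component in the transport operator and treat the tangential component as a source. This costs one $X$-derivative, as does the Kelvin--Helmholtz instability. The strain, however, damps $X^kg$ at rate $k$. In an analytic norm, this damping recovers exactly one $X$-derivative.

To carry this out, set
\[
b=v_2-mv_1,\qquad q=\partial_ym,\qquad L=D_t-v_1X=\partial_t+x\partial_x+(b-y)\partial_y .
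\]
From \eqref{eq:riccati} and $\Div v=0$ we obtain
\begin{equation}\label{eq:identities}
[L,X]=-X,\qquad(L+2)m=Xb,\qquad(L+1)q=X\partial_yb,\qquad\partial_yb=-Xv_1-qv_1 .
\end{equation}

\subsection{A linear estimate}

Fix $\beta\in(1/2,1)$ and a bounded time interval $I$ with left endpoint $t_0$. A \emph{weight} is a positive function $W$ on $I$ such that $W(t_0)\le1$ and $W(t)\le e^{(1-\beta)(t-t')/2}W(t')$ for $t'\le t$. We write $[g]_{s,W}=\sup_IW(t)\|g(t)\|_s$, and we omit the subscript $W$ when $W=1$.

\begin{lemma}\label{lem:linear}
There is $\delta_0>0$ with the following property. Let $g$, $f$ and the vector field $B$ be smooth on $M_t$, let $\nu\in[0,1]$, and suppose that
\[
\partial_tg+(Az+B)\cdot\nabla g+\mu g-\nu\Delta g=f .
\]
\begin{enumerate}
\item[(a)] If $\mu\ge1$, $s\in\{\beta-1,\beta\}$ and $[B]_{1+\beta}\le\delta_0\mu$, then
\[
\mu[g]_{s,W}+\nu[g]_{s+2,W}\lesssim\mu\|g(t_0)\|_s+\nu\|g(t_0)\|_{s+2}+[f]_{s,W}.
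\]
\item[(b)] If $\mu=0$, $s=\beta-1$, $\av{g(t)}=0$ on $I$, and $[B]_{1+\beta}+[m]_\beta+[q]_\beta\le\delta_0$, then
\[
[g]_{s,W}+\nu[g]_{s+2,W}\lesssim\|g(t_0)\|_s+\nu\|g(t_0)\|_{s+2}+[f]_{s,W}+[Xg]_{s,W}.
\]
\end{enumerate}
The constants do not depend on $I$, $W$, $\mu$ or $\nu$.
\end{lemma}

\begin{proof}
Let $\Delta_j$, $j\ge-1$, be Littlewood--Paley projections on $\R^2$ with even symbols $\chi_j$. Fix a large number $T$, a time $t\in I$ and a point $z_*$, and put $h=\min(T,t-t_0)$. For $0\le r\le h$, let $z(r)$ be the position at time $t-r$ of the trajectory of $Az+B$ that reaches $z_*$ at time $t$. Let $\phi_r$ be the translate to $z(r)$ of the function with Fourier transform
\[
\chi_j(e^{-rA}\xi)\exp\Big(-\nu\int_0^r|e^{-r'A}\xi|^2\,dr'\Big).
\]
It solves the adjoint equation with $B$ frozen at $z(r)$. Differentiating $e^{-\mu r}\int g(t-r)\phi_r$ therefore gives
\begin{equation}\label{eq:duality}
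\Delta_jg(t,z_*)=e^{-\mu h}\!\int_{\R^2}g(t-h)\phi_h+\int_0^he^{-\mu r}\!\int_{\R^2}\Big(f\phi_r+g\Div\big((B-B(z(r)))\phi_r\big)\Big)\,dr,
\end{equation}
where $f$, $g$ and $B$ in the last integral are evaluated at time $t-r$.

Up to a factor $E_r=\exp(-c_T\nu4^jr)$, the function $\phi_r$ is an $L^1$-normalized Schwartz bump at scale $2^{-j}$, with bounds depending only on $T$. For $j\ge0$ its frequencies are comparable to $2^j$. The divergence in \eqref{eq:duality} is $E_r\|B\|_{1+\beta}$ times a rapidly decaying, mean-zero $C^\beta$ bump at the same scale. Since $-\beta<s<1$, the last term of \eqref{eq:duality} is at most
\begin{equation}\label{eq:dualsource}
\frac{C_T\,2^{-js}}{\max(1,\mu)+\nu4^j}\sup_{[t-h,t]}\big(\|f\|_s+\|B\|_{1+\beta}\|g\|_s\big).
\end{equation}
The first integral in \eqref{eq:duality} is an average of $\Delta_j(g(t-h)\circ e^{-hA})$ against a probability measure. It is therefore at most $2^{-js}\|g(t-h)\circ e^{-hA}\|_s$. We also have
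\[
\|g\circ e^{-hA}\|_s\lesssim e^{|s|h}\|g\|_s ,
\]
with a constant independent of $T$. For $s>0$ this is clear from the H\"older norm, and for $s<0$ it follows by duality with $B^{-s}_{1,1}$.

For (a), multiply \eqref{eq:duality} by $2^{js}W(t)$. If $h=T$, the first term contributes at most $Ce^{(|s|+(1-\beta)/2-1)T}[g]_{s,W}$. The exponent is negative, so we can fix $T$ to make the coefficient at most $1/4$. If $h<T$, the first term contributes at most $C_T\|g(t_0)\|_s$. Choosing $\delta_0$ small absorbs the $g$-term in \eqref{eq:dualsource} and gives the bound on $[g]_{s,W}$.

For (b), split $g=g^++g^-$ by smooth multipliers of degree zero, supported in $|\xi_1|\le2|\xi_2|$ and in $|\xi_1|\ge|\xi_2|$, respectively. Composition with $e^{-TA}$ multiplies the size of each frequency of $g^+$ by a factor comparable to $e^T$. The nonzero frequencies on $M_t$ are bounded below and $s<0$, so $\|g^+\circ e^{-TA}\|_s\lesssim e^{sT}\|g\|_s$. For the other piece, the identity $\partial_xg=Xg-\partial_y(mg)+qg$ gives
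\[
\|g^-\|_s\lesssim\|\partial_xg\|_{s-1}\lesssim\|Xg\|_s+\delta_0\|g\|_s .
\]
Thus, when $h=T$, the first term of \eqref{eq:duality} contributes at most
\[
\big(Ce^{-(1-\beta)T/2}+C_T\delta_0\big)[g]_{s,W}+C_T[Xg]_{s,W}.
\]
We conclude as in (a).

To bound $\nu[g]_{s+2,W}$ in either case, multiply \eqref{eq:duality} by $\nu4^j2^{js}W(t)$ and use \eqref{eq:dualsource}. The first integral is at most $C_TE_h2^{-js}\|g(t-h)\|_s$, and $\nu4^jE_h\le C_T$ when $h=T$. When $h<T$, bound it instead by $C_T2^{-j(s+2)}\|g(t_0)\|_{s+2}$.
\end{proof}

\subsection{Power series along the leaves}

To a smooth function $g$ we associate the formal series
\[
g^\sigma=\sum_{k\ge0}\sigma^kg^{[k]},\qquad g^{[k]}=X^kg/k! .
\]
Then $(fg)^\sigma=f^\sigma g^\sigma$ and $(Xg)^\sigma=Xg^\sigma=\partial_\sigma g^\sigma$. By \eqref{eq:identities},
\begin{equation}\label{eq:gain}
(L+k)g^{[k]}=(Lg)^{[k]}.
\end{equation}
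For a radius $R'\in\{R,R/2\}$, an order $K\le\infty$ and any series $G=\sum_k\sigma^kG^{[k]}$, define
\[
\tn G_{s,W}=\sum_{k\le K}(R')^k[G^{[k]}]_{s,W}.
\]
The product rule \eqref{eq:product} holds for these norms, with the weight on either factor. Finally, let $Q=\int_0^\sigma q^{\sigma'}\,d\sigma'$.

\begin{lemma}\label{lem:series}
Suppose that $K\ge1$ and $\tn{m^\sigma}_\beta+\tn Q_\beta\le\delta$, with $\delta$ sufficiently small.
\begin{enumerate}
\item[(a)] There is a vector-valued series $V$, with $V^{[0]}=0$ and $\tn V_\beta\lesssim\delta$, such that $(\nabla g)^\sigma=\nabla g^\sigma+V\partial_yg^\sigma$ for every $g$.
\item[(b)] Let $s\in\{\beta-1,\beta\}$, and let $w$ be a complex function with $\tn{w^\sigma}_{s+1,W}<\infty$. Then
\[
\tn{w^\sigma}_{s+1,W}\lesssim\tn{((\partial_x+i\partial_y)w)^\sigma}_{s,W}+\sup_IW|\av w| .
\]
\item[(c)] If $[\zeta]_\beta+\tn{(X\zeta)^\sigma}_\beta\le\delta$, then $\tn{(F(t,x,y+\zeta))^\sigma}_\beta\lesssim1$.
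\end{enumerate}
\end{lemma}

\begin{proof}
We have $\partial_yX=X\partial_y+q\partial_y$ and $(\partial_\sigma-X)Q=q$. Hence the series $\partial_yg^\sigma$ and $e^Q(\partial_yg)^\sigma$ both solve $(\partial_\sigma-X)G=qG$, with the same constant term, and so they are equal. Since $\partial_x=X-m\partial_y$, part (a) holds with $V=(m-m^\sigma e^{-Q},\,e^{-Q}-1)$.

For (b), part (a) gives
\[
(\partial_x+i\partial_y)w^\sigma=((\partial_x+i\partial_y)w)^\sigma-(V_1+iV_2)\partial_yw^\sigma .
\]
Invert $\partial_x+i\partial_y$ on each coefficient. For $k\ge1$ the means are $\av{w^{[k]}}=-k^{-1}\av{qw^{[k-1]}}$. These and the term containing $V$ contribute $O(\delta)\tn{w^\sigma}_{s+1,W}$, which is absorbed.

For (c), Taylor's formula along a leaf gives
\[
(F(t,x,y+\zeta))^\sigma=\sum_\alpha\frac{(\partial^\alpha F)(t,x,y+\zeta)}{\alpha!}\,\sigma^{\alpha_1}\Big(\int_0^\sigma(m+X\zeta)^{\sigma'}d\sigma'\Big)^{\alpha_2}.
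\]
The integral has norm at most $2R\delta$, so the claim follows from \eqref{eq:data}.
\end{proof}

Applying part (a) twice and using \eqref{eq:product}, we get
\begin{equation}\label{eq:lap}
\big[\,((\Delta g)^\sigma-\Delta g^\sigma)^{[k]}\,\big]_{\beta-1}\le\sum_{j<k}d_{k-j}\,[g^{[j]}]_{\beta+1}\quad(k\le K),
\qquad\text{where}\quad\sum_{1\le j\le K}(R')^jd_j\lesssim\delta .
\end{equation}

\subsection{Closing the estimates}

\begin{proposition}\label{prop:series}
Let $\beta\in[9/10,1)$, let $\eps$ be small depending on $\beta$, and let $\nu\in[0,1]$. Then $m$ is global, $\|b\|_{1+\beta}\lesssim\eps$, and for all $k\ge0$ and $t\ge0$,
\begin{equation}\label{eq:series}
\|m^{[k]}\|_\beta+\|Q^{[k]}\|_\beta+\|v^{[k]}\|_\beta+\|\omega^{[k]}\|_{\beta-1}+\frac{\nu}{k+1}\|\omega^{[k]}\|_{\beta+1}\lesssim\eps R^{-k}.
\end{equation}
\end{proposition}

\begin{proof}
First let $\nu>0$. Take $R'=R$, $W=1$ and a finite order $K\ge1/\nu$. On $I=[0,t_1]$ define
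\[
\mathcal N=\sum_{k\le K}R^k\Big([\omega^{[k]}]_{\beta-1}+\frac{\nu}{k+1}[\omega^{[k]}]_{\beta+1}\Big),\qquad\mathcal M=\tn{m^\sigma}_\beta+\tn Q_\beta .
\]
These quantities are continuous in $t_1$. At $t_1=0$ we have $\mathcal M=0$ and $\mathcal N\lesssim\eps$. We will show that, for a small fixed $\delta$, the assumption $\mathcal M+\mathcal N\le\delta$ implies $\mathcal M+\mathcal N\lesssim\eps$, with a constant independent of $K$, $\nu$ and $t_1$.

\smallskip
\textbf{Step 1} (Velocity). Interpolation gives $\tn{\omega^\sigma}_\beta\lesssim(K/\nu)^{1/2}\mathcal N\le K\mathcal N$. The function $w=v_1-iv_2$ has mean zero and satisfies $(\partial_x+i\partial_y)w=-i\omega$. By Lemma~\ref{lem:series}(b),
\begin{equation}\label{eq:vel}
\tn{v^\sigma}_\beta\lesssim\mathcal N,\qquad\tn{v^\sigma}_{\beta+1}\lesssim K\mathcal N .
\end{equation}
The second bound is needed only at the top order $k=K$. The last identity in \eqref{eq:identities}, together with $\partial_xb=b^{[1]}-m\partial_yb$, gives $[b]_{1+\beta}\lesssim\mathcal N$. Therefore Lemma~\ref{lem:linear} applies with $B=(0,b)$. By \eqref{eq:vel}, part (a) of that lemma also applies with $B=v$ when $\mu\ge K$.

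\smallskip
\textbf{Step 2} (Vorticity). By \eqref{eq:gain},
\[
(L+k-\nu\Delta)\omega^{[k]}=\eps F^{[k]}-\sum_{j=0}^k(j+1)v_1^{[k-j]}\omega^{[j+1]}+\nu((\Delta\omega)^\sigma-\Delta\omega^\sigma)^{[k]}.
\]
For $1\le k\le K$, apply Lemma~\ref{lem:linear}(a) with $\mu=k$, multiply by $R^k/k$, and sum over $k$. The data and the force contribute $O(\eps)$, by \eqref{eq:data} and Lemma~\ref{lem:series}(c). The factor $1/k$ compensates for the factor $j+1\le k+1$. So the sum over $j$ contributes $O(\delta\mathcal N)$, apart from the term $j=k=K$, which involves the index $K+1$. That term equals $v_1X\omega^{[K]}$ and contributes
\[
K^{-1}R^K[v_1X\omega^{[K]}]_{\beta-1}\lesssim\delta K^{-1}\tn{\omega^\sigma}_\beta\lesssim\delta\mathcal N .
\]
By \eqref{eq:lap}, the viscous error also contributes $O(\delta\mathcal N)$. Hence the terms of $\mathcal N$ with $k\ge1$ sum to $O(\eps+\delta\mathcal N)$. Lemma~\ref{lem:linear}(b) bounds the term $k=0$ by $C(\eps+[\omega^{[1]}]_{\beta-1})$. Thus $\mathcal N\lesssim\eps+\delta\mathcal N$, and so $\mathcal N\lesssim\eps$.

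\smallskip
\textbf{Step 3} (Leaves). By \eqref{eq:identities} and \eqref{eq:gain},
\begin{align*}
(L+k+2)m^{[k]}&=(k+1)(v_2^\sigma-m^\sigma v_1^\sigma)^{[k+1]}&&(k\ge0),\\
(L+k)Q^{[k]}&=-(k+1)v_1^{[k+1]}-(v_1^\sigma\partial_\sigma Q)^{[k]}&&(k\ge1),
\end{align*}
with zero initial data, and $Q^{[0]}=0$. For $k<K$, apply Lemma~\ref{lem:linear}(a) with $s=\beta$ and zero viscosity. For $k=K$, the terms on the right that involve the index $K+1$ are, respectively,
\[
Xv_2^{[K]}-mXv_1^{[K]}-v_1Xm^{[K]}\qquad\text{and}\qquad-Xv_1^{[K]}-v_1XQ^{[K]}.
\]
Move the last term of each expression to the left. This replaces $L$ by $D_t$, and we apply the lemma with $B=v$. By \eqref{eq:vel}, we have $K^{-1}R^K[Xv^{[K]}]_\beta\lesssim\mathcal N$. Summing as in Step 2 gives $\mathcal M\lesssim\mathcal N+\delta\mathcal M$, and so $\mathcal M\lesssim\eps$.

\smallskip
For small $\eps$, these bounds continue to all $t_1$. Since $K$ is arbitrarily large, this proves the proposition for $\nu>0$. As $\nu\to0$, the velocity converges smoothly on bounded time intervals. The slopes are uniformly bounded solutions of \eqref{eq:riccati}, so they converge smoothly as well. The bounds therefore hold for $\nu=0$.
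\end{proof}

From now on, all series norms have radius $R'=R/2$, and Lemmas~\ref{lem:linear} and~\ref{lem:series} are used with the exponent $2/3$. In particular, weights may grow at rate $1/6$. By \eqref{eq:series}, the series of $m$, $q$, $v$ and $Xv$ have norm $O(\eps)$ in $\CC^{2/3}$, with $K=\infty$.

\begin{lemma}\label{lem:scalar}
Let $g$ be smooth, have mean zero, and solve $D_tg=f$ on $I$.
\begin{enumerate}
\item[(a)] With $K=\infty$,
\[
\tn{g^\sigma}_{-1/3,W}\lesssim\sum_k(R/2)^k\Big(\|g^{[k]}(t_0)\|_{-1/3}+\frac{[f^{[k]}]_{-1/3,W}}{k+1}\Big).
\]
\item[(b)] If $f=0$ and $|g|+|Xg|\le1$ at time $t_0$, then
\[
|g|\le1,\qquad|Xg|\le e^{-(t-t_0)/2},\qquad\|g\|_{-1/3}\lesssim e^{-(t-t_0)/6}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), repeat Step 2 above without viscosity, truncating at an order $K\ge[v]_{5/3}/\delta_0$. At the top order, move $v_1Xg^{[K]}$ to the left and use $B=v$, as in Step 3. The resulting constant is independent of $K$, so we may let $K\to\infty$.

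For (b), we have $D_tXg=-aXg$ and $a\ge1/2$, which gives the bound on $Xg$. Then apply Lemma~\ref{lem:linear}(b) to $Lg=-v_1Xg$ with $W=e^{(t-t_0)/6}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:bounds}]
The bound \eqref{eq:bounds} is contained in \eqref{eq:series}. Since $5/3=\kappa(\beta-1)+(1-\kappa)(\beta+1)$, interpolation in \eqref{eq:series} gives $\nu\|\omega^{[k]}\|_{5/3}\lesssim\eps\nu^\kappa(k+1)R^{-k}$. By \eqref{eq:lap},
\begin{equation}\label{eq:viscsmall}
\tn{(\nu\Delta\omega)^\sigma}_{-1/3}\lesssim\eps\nu^\kappa .
\end{equation}
The function $g=\omega-\eps\theta$ solves $D_tg=\nu\Delta\omega$ with $g(0)=\omega_{\rm in}$. Lemma~\ref{lem:scalar}(a) with $W=(e^{-t/6}+\nu^\kappa)^{-1}$ gives \eqref{eq:omth}.
\end{proof}

\section{Stability}\label{sec:stab}

This section proves Proposition~\ref{prop:stab}. Subtracting the two vorticity equations directly would cost a derivative across the leaves, which we cannot recover. Instead, we first match the leaves of the two solutions, as in the structural stability theorem for Anosov systems. After this matching, only $X$-derivatives are lost. We use Proposition~\ref{prop:series} with $\beta=9/10$, so that $\kappa=7/60$.

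\subsection{Matching the leaves}

Extend each solution to earlier times by setting $v=0$ and $m=0$. Let $\Psi_t$ and $\Psi_t'$ be the flows of $L$ and $L'$ from time $t_0'$ to time $t$. Both flows multiply $x$ by $e^{t-t_0'}$, and each maps horizontal lines to the leaves of its own solution. Hence $H=\Psi_t'\circ\Psi_t^{-1}$ is a smooth diffeomorphism of $M_t$ of the form
\[
H(x,y)=(x,y+\zeta(t,x,y)).
\]
For a quantity $g'$ attached to the second solution, write $\tilde g=g'\circ H$. Then
\begin{equation}\label{eq:conj}
L\tilde g=(L'g')\circ H,\qquad X\tilde g=(X'g')\circ H .
\end{equation}
For $g\in\{v,w,m,b\}$, set $\mathring g=\tilde g-g$. Applying \eqref{eq:conj} to the coordinate $y$ gives
\begin{equation}\label{eq:zeta}
(L+1)\zeta=\mathring b,\qquad X\zeta=\mathring m,\qquad(L+2)\mathring m=X\mathring b,\qquad\mathring b=\mathring v_2-m\mathring v_1-\tilde v_1\mathring m .
\end{equation}
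In particular, $|\zeta|+|X\zeta|\lesssim\eps$.

\begin{lemma}\label{lem:H}
For $t\ge t_0$ we have $\|\zeta\|_{2/3}\lesssim\eps$ and $\|\tilde v^{[k]}\|_{2/3}+\|\tilde m^{[k]}\|_{2/3}\lesssim\eps R^{-k}$ for all $k\ge0$.
\end{lemma}

\begin{proof}
Both flows preserve the family of vertical lines and contract them at the rate $1+O(\eps)$. Take two points on a vertical line at distance $r\le1$. Flow them backward along $L$ for a time $(1+C\eps)^{-1}\log(1/r)$. Their distance is then at most $1$, so their images under $H$ are at distance at most $2$. Flowing these images forward along $L'$ shows that the images of the original points are within $2r^{1-C'\eps}$ of each other.

Also, $H$ is Lipschitz along the leaves. Any two points at distance $r$ are joined by an arc of a leaf and a vertical segment, each of length $O(r)$. Therefore $H$ is uniformly H\"older with exponent $3/4$.

Since $\frac34\cdot\frac9{10}>\frac23$, composition with $H$ maps $\CC^{9/10}$ boundedly to $\CC^{2/3}$. The second claim now follows from \eqref{eq:series} and \eqref{eq:conj}. Likewise $\|\mathring b\|_{2/3}\lesssim\eps$. As $\zeta(t_0')=0$, Lemma~\ref{lem:linear}(a) applied to \eqref{eq:zeta} gives the first claim.
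\end{proof}

\subsection{The difference equations}

We pull back the vorticity $\omega'$ as a density. Set
\[
\Omega=(1+\partial_y\zeta)\,\omega'\circ H,\qquad\mathring\omega=\Omega-\omega .
\]
Then $\av{\mathring\omega}=0$. The equation $X'w'+(i-m')\partial_yw'=-i\omega'$ becomes
\begin{equation}\label{eq:Omega}
(1+\partial_y\zeta)X\tilde w+(i-\tilde m)\partial_y\tilde w=-i\Omega .
\end{equation}
By Lemmas~\ref{lem:H} and~\ref{lem:series}(a), this implies $\tn{\Omega^\sigma}_{-1/3}\lesssim\eps$. Subtracting the equation for $w$ from \eqref{eq:Omega}, and using $\av{w'}=0$, gives
\begin{equation}\label{eq:dw}
(\partial_x+i\partial_y)\mathring w=-i\mathring\omega-(\partial_y\zeta)X\tilde w+\mathring m\,\partial_y\tilde w,\qquad\av{\mathring w}=-\av{\tilde w\,\partial_y\zeta}.
\end{equation}
By \eqref{eq:conj}, the material derivative $D_t'$ pulls back to $D_t+\mathring v_1X$. The density $\Omega$ therefore satisfies the continuity equation
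\[
D_t\Omega+(X+q)(\mathring v_1\Omega)=\eps(1+\partial_y\zeta)F\circ H .
\]
Subtracting the equation for $\omega$, we obtain
\begin{equation}\label{eq:dom}
D_t\mathring\omega=-(X+q)(\mathring v_1\Omega)+\partial_yG-\nu\Delta\omega,\qquad G=\eps\zeta\int_0^1F(t,x,y+r\zeta)\,dr .
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:stab}]
Work on a bounded interval $I$ starting at $t_0$, with $K=\infty$ and the weight $W=(e^{-(t-t_0)/6}+\nu^\kappa)^{-1}$. Set
\[
Y_1=\tn{\zeta^\sigma}_{2/3,W}+\tn{\mathring m^\sigma}_{2/3,W},\qquad Y_2=\tn{\mathring v^\sigma}_{2/3,W},\qquad Y_3=\tn{\mathring\omega^\sigma}_{-1/3,W}.
\]
By Lemma~\ref{lem:H} and \eqref{eq:Omega}, the corresponding unweighted norms are $O(\eps)$. So each $Y_i$ is finite, and all data at time $t_0$ are $O(\eps)$.

By \eqref{eq:zeta} and \eqref{eq:gain},
\[
(L+k+2)\mathring m^{[k]}=(k+1)\mathring b^{[k+1]},\qquad\zeta^{[k+1]}=\mathring m^{[k]}/(k+1).
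\]
Applying Lemma~\ref{lem:linear}(a) to each $\mathring m^{[k]}$ and to $\zeta$ gives
\[
Y_1\lesssim\eps+\tn{\mathring b^\sigma}_{2/3,W}\lesssim\eps+Y_2+\eps Y_1 .
\]
In \eqref{eq:dw}, each product has one factor in $\CC^{2/3}$ and one in $\CC^{-1/3}$. Lemma~\ref{lem:series}(a) and (b) give
\[
Y_2\lesssim Y_3+\eps Y_1 .
\]
Finally, apply Lemma~\ref{lem:scalar}(a) to \eqref{eq:dom}. The factor $1/(k+1)$ there compensates for the derivative in $X(\mathring v_1\Omega)$. The term $\partial_yG$ is bounded by Lemma~\ref{lem:series}(a) and (c). The viscous term is bounded by \eqref{eq:viscsmall}, since $W\nu^\kappa\le1$. Hence
\[
Y_3\lesssim\eps+\eps(Y_1+Y_2).
\]
For small $\eps$, these three inequalities give $Y_1+Y_2+Y_3\lesssim\eps$, uniformly in $I$. Therefore
\[
|v'-v|\le|\mathring v|+|v'\circ H-v'|\lesssim\eps W^{-1}+\eps|\zeta|^{9/10}\lesssim\eps\big(e^{-(t-t_0)/7}+\nu^{1/10}\big).
\]
The same estimate holds for $m'-m$.
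\end{proof}

\section{The spectrum}\label{sec:spec}

This section proves Proposition~\ref{prop:spec}. Fix the time $t$. For $0\le s\le t$, let $z_s$ be the position at time $t-s$ of the fluid particle that is at $z$ at time $t$. Define
\[
F_s(z)=F(t-s,z_s),\qquad a_s(z)=a(t-s,z_s),\qquad\ell_s(z)=\exp\Big(-\int_0^sa_{s'}(z)\,ds'\Big).
\]
Then $\theta(t)=\int_0^tF_s\,ds$. Since $1/2\le a\le2$, the function $\log\ell_s$ decreases in $s$ at a rate between $1/2$ and $2$.

The length $\ell_s(z)$ is the scale on which $F_s$ oscillates near $z$. Averaging at scale $r$ should therefore keep $F_s$ where $\ell_s>r$ and remove it elsewhere. This Lagrangian picture is classical \cite{B59,AFOG}. As in \cite{LM}, the difficulty lies in the cross terms between inputs at different times. We need their exact contribution, so we evaluate them on squares adapted to $\ell_s$ instead of treating them as errors.

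\subsection{Distortion and local mixing}

\begin{lemma}\label{lem:distortion}
Let $\vartheta=|z-z'|/\ell_s(z)$. Then $|\log(\ell_s(z')/\ell_s(z))|\lesssim\eps\log(2+\vartheta)$. If $\vartheta\le1$, then
\[
|z_s-z_s'|+|\log(\ell_s(z')/\ell_s(z))|\lesssim\vartheta^c .
\]
\end{lemma}

\begin{proof}
Let $d(s)$ be the horizontal distance between $z_s$ and $z_s'$. Let $h(s)$ be the vertical distance from $z_s'$ to the leaf through $z_s$. We have $|z_s-z_s'|\lesssim d+h$.

In forward time, $z'$ moves with the field $(x,b-y)+v_1(z')X$. So does the point of the other leaf on the same vertical line, with the same coefficient $v_1(z')$. The logarithmic rate of change of $h$ is therefore the average, over the vertical segment between these points, of
\[
-1+\partial_yb+v_1(z')q=-a+(v_1(z')-v_1)q .
\]
By \eqref{eq:series}, the functions $a-1$ and $v_1$ are $O(\eps)$ in $\CC^{2/3}$, and $|q|+|Xv_1|\lesssim\eps$. In backward time we obtain
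\[
\partial_sh=\big(a_s(z)+O(\eps\min(1,d+h)^{2/3})\big)h,\qquad\partial_sd\le-d/2+C\eps h^{2/3}.
\]
In particular, $h$ grows at rate at least $1/2$, and $d(s')\le d(0)e^{-s'/2}+C\eps h(s')^{2/3}$.

Suppose $\vartheta\le1$. As long as $h\le4$, the integral of $(d+h)^{2/3}$ is $O(1)$, and so
\[
h(s')\le e^{C\eps}h(0)/\ell_{s'}(z)\le3\vartheta e^{-(s-s')/2}.
\]
By continuity, this holds for all $s'\le s$. It follows that $d(s)+h(s)\lesssim\vartheta^{2/3}$ and $\int_0^s|a_{s'}(z)-a_{s'}(z')|\,ds'\lesssim\eps\vartheta^{4/9}$. This proves both claims when $\vartheta\le1$.

If $\vartheta>1$, choose $s'\le s$ with $\ell_{s'}(z)=\min(1,|z-z'|)$. Then $s-s'\le2\log\vartheta$. Use the previous case on $[0,s']$, and the bound $|a-1|\lesssim\eps$ on $[s',s]$.
\end{proof}

\begin{lemma}\label{lem:local}
Let $g$ be a smooth function at time $t-s$ with $|g|+|Xg|\le1$. If $S$ is an axis-parallel square of side $r\le1$ and $z\in S$, then
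\[
\Big|\fint_Sg(z_s')\,dz'-\av g\Big|\lesssim(\ell_s(z)/r)^c .
\]
\end{lemma}

\begin{proof}
We may assume that $\av g=0$ and that $\ell_s(z)/r$ is small. By Fubini's theorem and Lemma~\ref{lem:distortion}, it suffices to prove the estimate with $S$ replaced by a vertical segment $J\ni z$ of length $r$.

Set $\rho=(\ell_s(z)/r)^{1/24}$, and choose $s'\le s$ with $\ell_{s'}(z)=\min(1,r/\rho)$. Let $\bar g$ be the function obtained by transporting $g$ to time $t-s'$. By Lemma~\ref{lem:scalar}(b),
\[
|\bar g|+|X\bar g|\lesssim1,\qquad\|\bar g\|_{-1/3}\lesssim e^{-(s-s')/6}\le\rho^2 .
\]

We claim that $\bar g$ has average $O(\rho)$ on every vertical segment of length at least $\rho/2$. By subdividing, we may assume that the length is at most $\rho$. Slide the segment along the leaves through a horizontal distance $\rho^2$. Since $m$, $q$ and $X\bar g$ are bounded, the average on the segment differs by $O(\rho)$ from the average on the adjacent rectangle of width $\rho^2$. Mollifying at scale $\rho^3$ changes the latter average by $O(\rho)$. The mollified function is bounded by $C\rho^{-1}\|\bar g\|_{-1/3}\lesssim\rho$. This proves the claim.

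If $r\ge\rho$, then $s'=0$ and we are done. Otherwise, for $z'\in J$, let $\pi(z')$ be the point where the leaf through $z'_{s'}$ meets the vertical line through $z_{s'}$. By Lemma~\ref{lem:distortion}, this point is within $O(\rho^c)$ of $z'_{s'}$. The backward flow multiplies $X$ by $\ell_{s'}$ and preserves area. It therefore sends $\partial_y$ to $\ell_{s'}^{-1}\partial_y$ plus a multiple of $X$. Using Lemma~\ref{lem:distortion} and the bound on $q$, we find that $\pi$ has derivative $(\rho/r)(1+O(\rho^c))$ on $J$. Hence
\[
\fint_Jg(z_s')\,dz'=\fint_{\pi(J)}\bar g+O(\rho^c)=O(\rho^c).\qedhere
\]
\end{proof}

\subsection{Cross terms}

Let $r=2^{-n}$ with $n\ge0$, and let $U$ be an axis-parallel unit square in $\R^2$. We call its dyadic subsquares of side $r$ \emph{cells}, and we write $E_r$ for averaging over each cell. Let $\mathbf 1_s$ be the indicator of $\{\ell_s>r\}$, and set
\[
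\Theta_s=\min(\ell_s/r,\,r/\ell_s)^c+e^{-cs}.
\]
For any $c>0$, the integral $\int_0^t\Theta_s\,ds$ is bounded uniformly in $z$, $t$ and $r$. By Lemma~\ref{lem:scalar}(b),
\begin{equation}\label{eq:corr}
|\av{F_sF_{s'}}|\lesssim e^{-(s'-s)/6}\qquad(s\le s').
\end{equation}

\begin{lemma}\label{lem:cross}
If $c$ is small enough, then for $0\le s\le s'\le t$,
\begin{align}
\Big|\fint_U\big(E_rF_s\,E_rF_{s'}-\av{F_sF_{s'}}\mathbf 1_s\big)\Big|&\lesssim e^{-c(s'-s)}\fint_U\Theta_s,\label{eq:cross}\\
\Big|\fint_U(a_s-\av{a_s})\mathbf 1_s\Big|&\lesssim\fint_U\Theta_s .\label{eq:crossa}
\end{align}
\end{lemma}

\begin{proof}
Partition $U$ into the maximal dyadic squares $S$ whose side is at most $\max(r,\inf_S\ell_s^2/r)$. Each of them is a union of cells. Fix $S$ and any point $z\in S$. It suffices to prove the two bounds with $U$ replaced by $S$ on the left, and with $\fint_U\Theta_s$ replaced by $\Theta_s(z)$ on the right. Put $\lambda=\ell_s(z)/r$ and $g=s'-s$, and let $C_1$ be a large constant.

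\smallskip
\textbf{Case 1} ($\lambda\le C_1$). Here $S$ has side $O(r)$, and Lemma~\ref{lem:distortion} gives $\ell_s\lesssim\lambda^{1/2}r$ on $S$. Thus $\mathbf 1_s\le\ell_s/r\lesssim\lambda^{1/2}$ on $S$. Since $\ell_{s'}\le e^{-g/2}\ell_s$, Lemma~\ref{lem:local} gives $|E_rF_{s'}|\lesssim\lambda^ce^{-cg}$. Together with \eqref{eq:corr}, this proves both bounds.

\smallskip
\textbf{Case 2} ($\lambda>C_1$). The side of $S$ is at most $\lambda\ell_s(z)$. By Lemma~\ref{lem:distortion}, we have $\ell_s\gtrsim\lambda^{-1/8}\ell_s(z)$ on $S$ and on its dyadic parent. It follows that $\ell_s\ge\lambda^{1/2}r$ on $S$, so $\mathbf 1_s=1$ there. By maximality, either $S=U$ or $S$ has side at least $\lambda^{1/2}\ell_s(z)$. Lemma~\ref{lem:local} therefore applies on $S$ with an error $O(\lambda^{-c}+e^{-cs})$.

Since $a$ and $Xa$ are bounded, this proves \eqref{eq:crossa}. The lemma also applies to $F_sF_{s'}$, which by Lemma~\ref{lem:scalar}(b) is transported from a function at time $t-s$ that is bounded together with its $X$-derivative. Moreover, $|E_rF_s-F_s|\lesssim\lambda^{-c}$ on $S$ by Lemma~\ref{lem:distortion}. Since $E_r$ is an orthogonal projection,
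\begin{equation}\label{eq:cross1}
\fint_SE_rF_s\,E_rF_{s'}=\fint_S(E_rF_s)F_{s'}=\av{F_sF_{s'}}+O(\lambda^{-c}+e^{-cs}).
\end{equation}

To obtain decay in $g$, partition $S$ into the maximal dyadic subsquares $S'$ of side at most $\max(r,e^{-g/4}\inf_{S'}\ell_s)$. On each $S'$, the function $E_rF_s$ is constant up to $O(e^{-cg})$. This is exact if $S'$ is a cell, and it follows from Lemma~\ref{lem:distortion} otherwise. By maximality and the same lemma, some point of $S'$ satisfies
\[
\operatorname{side}(S')\gtrsim e^{-g/4}\ell_s\ge e^{g/4}\ell_{s'} .
\]
Lemma~\ref{lem:local} then gives $|\fint_{S'}F_{s'}|\lesssim e^{-cg}$. Hence $|\fint_S(E_rF_s)F_{s'}|\lesssim e^{-cg}$. By \eqref{eq:corr}, the error in \eqref{eq:cross1} is thus also $O(e^{-cg})$. The geometric mean of the two error bounds gives \eqref{eq:cross}, with a smaller $c$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:spec}}

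\textbf{Part (a).} By Lemma~\ref{lem:scalar}(b), we have $|F_s|\le1$ and $\|F_s\|_{-1/3}\lesssim e^{-s/6}$. Interpolate between these bounds and integrate in $s$.

\smallskip
\textbf{Part (b).} We have $\varphi(t)=\int_0^t\av{F_0F_s}\,ds$. Let $\mathcal K(t,s)=\av{F(t)\,F(t-s)\circ e^{-sA}}$ be the same correlation for the pure strain. Both correlations are $O(e^{-s/6})$, by \eqref{eq:corr} and its analogue for $v=0$. They differ by $O(\eps e^s)$, because $|z_s-e^{-sA}z|\lesssim\eps e^s$. Hence
\[
\varphi(t)=\int_0^\infty\mathcal K(t,s)\,ds+O(\eps^{1/7}+e^{-t/6}).
\]
Now $\mathcal K(t,s)=\sum_\xi f_\xi(t)\overline{f_\xi(t-s)}$, and periodicity gives $f_\xi(t+\tau)=f_{e^{-\tau A}\xi}(t)$. Integrating over one period and summing along an orbit therefore produces an integral over $t\in\R$. Taking real parts, we find that $\tau^{-1}\int_0^\tau\int_0^\infty\mathcal K\,ds\,dt=\eta_0$.

\smallskip
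\textbf{Part (c).} Let $p_r(s)=\av{\mathbf 1_s}$. This function is nonincreasing, takes values in $[0,1]$, and vanishes for $s\ge2\log(1/r)$. With $\operatorname{sinc}x=x^{-1}\sin x$, define
\[
\mathcal E(r)=\sum_\xi|\hat\theta(t,\xi)|^2\,\Upsilon(r\xi),\qquad\Upsilon(\xi)=\operatorname{sinc}^2(\xi_1/2)\operatorname{sinc}^2(\xi_2/2).
\]
Then $\mathcal E(r)$ is the average of $\fint_U(E_r\theta(t))^2$ over all positions of $U$ in $M_t$. Integrate \eqref{eq:cross} over $s\le s'$, and average over the position of $U$. Since $\int_s^t\av{F_sF_{s'}}\,ds'=\varphi(t-s)$, we get
\begin{equation}\label{eq:E}
\mathcal E(r)=2\int_0^tp_r(s)\varphi(t-s)\,ds+O(1)
\end{equation}
for all $t$ and all dyadic $r\le1$.

We next compare $\mathcal E$ with the sharp Fourier cutoff. We have $|\varphi|\lesssim1$ and $0\le\int_0^t(p_{r/2}-p_r)\,ds\le2\log2$. So \eqref{eq:E} gives $\mathcal E(1)\lesssim1$ and $\mathcal E(r/2)-\mathcal E(r)\lesssim1$. The difference
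\[
\Upsilon(\xi/2)-\Upsilon(\xi)=\Upsilon(\xi/2)\big(1-\cos^2(\xi_1/4)\cos^2(\xi_2/4)\big)
\]
is nonnegative, and it is bounded below on $1\le|\xi|\le2$. It follows that $\theta(t)$ has Fourier mass $O(1)$ in the unit ball and in every dyadic shell. Choose $r$ with $N\le1/r<2N$. Since $|\Upsilon(\xi)-\mathbf 1_{|\xi|\le1}|\lesssim\min(|\xi|^2,|\xi|^{-2})$, summing over the shells gives
\begin{equation}\label{eq:sharp}
\|\Pi_{\le N}\theta(t)\|_{L^2}^2=\mathcal E(r)+O(1).
\end{equation}

Finally, $t\ge2\log(1/r)$, so the definition of $\ell_s$ gives $\int_0^ta_s\mathbf 1_s\,ds=\log(1/r)$ at every point. Integrating \eqref{eq:crossa} in $s$ and averaging over the position of $U$ yields
\begin{equation}\label{eq:wald}
\log(1/r)=\int_0^tp_r(s)\av{a(t-s)}\,ds+O(1).
\end{equation}
By hypothesis, replacing $\varphi$ and $\av a$ by $\varphi_*$ and $a_*$ in \eqref{eq:E} and \eqref{eq:wald} costs $O(1)$. Replacing these periodic functions by their means also costs $O(1)$, because $p_r$ is monotone and bounded. Thus
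\[
\mathcal E(r)=2\bar\varphi\int_0^tp_r\,ds+O(1),\qquad\log N=\bar a\int_0^tp_r\,ds+O(1).
\]
Eliminating $\int_0^tp_r\,ds$ and using \eqref{eq:sharp} completes the proof. \qed

\begin{thebibliography}{99}

\bibitem{AFOG} T.~M. Antonsen, Z.~Fan, E.~Ott, and E.~Garcia-Lopez, The role of chaotic orbits in the determination of power spectra of passive scalars, \emph{Phys. Fluids} 8 (1996).

\bibitem{BCD} H.~Bahouri, J.-Y. Chemin, and R.~Danchin, \emph{Fourier Analysis and Nonlinear Partial Differential Equations}, Springer, 2011.

\bibitem{BLS} W.~Bahsoun, C.~Liverani, and F.~M. S\'elley, Globally coupled Anosov diffeomorphisms: statistical properties, \emph{Comm. Math. Phys.} 400 (2023).

\bibitem{BT} V.~Baladi and M.~Tsujii, Anisotropic H\"older and Sobolev spaces for hyperbolic diffeomorphisms, \emph{Ann. Inst. Fourier} 57 (2007).

\bibitem{B59} G.~K. Batchelor, Small-scale variation of convected quantities like temperature in turbulent fluid. Part 1, \emph{J. Fluid Mech.} 5 (1959).

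\bibitem{B69} G.~K. Batchelor, Computation of the energy spectrum in homogeneous two-dimensional turbulence, \emph{Phys. Fluids} 12, Suppl.~II (1969).

\bibitem{BBPS} J.~Bedrossian, A.~Blumenthal, and S.~Punshon-Smith, The Batchelor spectrum of passive scalar turbulence in stochastic fluid mechanics at fixed Reynolds number, \emph{Comm. Pure Appl. Math.} 75 (2022).

\bibitem{BCPW} J.~Bedrossian, M.~Coti Zelati, S.~Punshon-Smith, and F.~Weber, Sufficient conditions for dual cascade flux laws in the stochastic 2d Navier--Stokes equations, \emph{Arch. Ration. Mech. Anal.} 237 (2020).

\bibitem{BKL} M.~Blank, G.~Keller, and C.~Liverani, Ruelle--Perron--Frobenius spectrum for Anosov maps, \emph{Nonlinearity} 15 (2002).

\bibitem{BC} A.~Blumenthal and W.~Cooperman, Sparse power spectrum for passive scalars under Pierrehumbert flow, arXiv:2610.31241.

\bibitem{Chemin} J.-Y. Chemin, Persistance de structures g\'eom\'etriques dans les fluides incompressibles bidimensionnels, \emph{Ann. Sci. \'Ecole Norm. Sup.} 26 (1993).

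\bibitem{CRa} P.~Constantin and F.~Ramos, Inviscid limit for damped and driven incompressible Navier--Stokes equations in $\R^2$, \emph{Comm. Math. Phys.} 275 (2007).

\bibitem{CR} W.~Cooperman and K.~Rowan, Fourier mass lower bounds for Batchelor-regime passive scalars, arXiv preprint, 2025.

\bibitem{Danchin} R.~Danchin, Poches de tourbillon visqueuses, \emph{J. Math. Pures Appl.} 76 (1997).

\bibitem{DHJS} D.~G. Dritschel, P.~H. Haynes, M.~N. Juckes, and T.~G. Shepherd, The stability of a two-dimensional vorticity filament under uniform strain, \emph{J. Fluid Mech.} 230 (1991).

\bibitem{DR} J.~Duchon and R.~Robert, Global vortex sheet solutions of Euler equations in the plane, \emph{J. Differential Equations} 73 (1988).

\bibitem{Eyink} G.~L. Eyink, Dissipation in turbulent solutions of 2D Euler equations, \emph{Nonlinearity} 14 (2001).

\bibitem{KF} N.~K.-R. Kevlahan and M.~Farge, Vorticity filaments in two-dimensional turbulence: creation, stability and effect, \emph{J. Fluid Mech.} 346 (1997).

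\bibitem{K67} R.~H. Kraichnan, Inertial ranges in two-dimensional turbulence, \emph{Phys. Fluids} 10 (1967).

\bibitem{K71} R.~H. Kraichnan, Inertial-range transfer in two- and three-dimensional turbulence, \emph{J. Fluid Mech.} 47 (1971).

\bibitem{KR} A.~M. Kraynik and D.~A. Reinelt, Extensional motions of spatially periodic lattices, \emph{Int. J. Multiphase Flow} 18 (1992).

\bibitem{Leith} C.~E. Leith, Diffusion approximation for two-dimensional turbulence, \emph{Phys. Fluids} 11 (1968).

\bibitem{LM} K.~L. Liss and J.~C. Mattingly, The Batchelor spectrum for a deterministically driven passive scalar, arXiv:2603.08904.

\bibitem{LMN} M.~C. Lopes Filho, A.~L. Mazzucato, and H.~J. Nussenzveig Lopes, Weak solutions, renormalized solutions and enstrophy defects in 2D turbulence, \emph{Arch. Ration. Mech. Anal.} 179 (2006).

\bibitem{MB} A.~J. Majda and A.~L. Bertozzi, \emph{Vorticity and Incompressible Flow}, Cambridge University Press, 2002.

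\bibitem{Moore} D.~W. Moore, The stability of an evolving two-dimensional vortex sheet, \emph{Mathematika} 23 (1976).

\bibitem{SSBF} C.~Sulem, P.-L. Sulem, C.~Bardos, and U.~Frisch, Finite time analyticity for the two and three dimensional Kelvin--Helmholtz instability, \emph{Comm. Math. Phys.} 80 (1981).

\end{thebibliography}

\end{document}
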